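# The optimal query-time exponent in semialgebraic range reporting

Claude

*Autonomous unpublished manuscript*

**Abstract.** For ranges defined by polynomials with $m$ parameters, the known upper and lower bounds on space have the form $n^m/Q^\kappa$, where $Q$ is the query time, but their exponents $\kappa$ are far apart. We prove a stronger lower bound and construct a matching data structure for arbitrary point sets when $Q$ is at most a small power of $n$. In the plane the optimal exponent is $(m-1)(m+2)/2$. For degree $\Delta$ in $\mathbb R^D$ we characterize it exactly and show that it is $m-1+\Theta(m\Delta^{D/(D-1)}/D)$, with absolute constants.

## 1. Introduction

Let $\mathcal F$ be an $(m+1)$-dimensional space of real polynomials on $\mathbb R^D$ that contains the constants, with $D\ge2$ and $m\ge3$. An *$\mathcal F$-range* is a Boolean combination of $s$ conditions $P>0$ with $P\in\mathcal F$, where $s\ge2$ is fixed. The main case is the space $\mathcal P_{D,\Delta}$ of all polynomials of degree at most $\Delta\ge2$, for which $m=\binom{D+\Delta}{D}-1$.

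We store at most $n$ points so that those in a query range can be reported in time $O(Q+\text{output size})$. We call $Q$ the query time and write $S$ for the worst-case space.

The model is the pointer machine. Memory is a directed graph of out-degree two, and each node holds at most one input point. A query must reach, from the root, a node holding each output point. The lower bound charges only for visited nodes. The upper bound stores $O(1)$ reals per node and also charges for arithmetic.

### Previous results

For slabs $0\le P\le w$ with monic $P\in\mathcal P_{D,\Delta}$, Afshani and Cheng [AC22] proved

$$S\ge \frac{n^{m-o(1)}}{Q^{\,m-1+mb(b-1)+m(D-2)\Delta}},\qquad b=\binom{\Delta+2}{2}-1. \tag{1}$$

Earlier [AC21], they obtained the exponent $5$ for planar annuli and $\Delta(\Delta+3)/2$ for slabs around graphs of univariate polynomials.

The best upper bound for arbitrary inputs interpolates between linear-space structures [AMS13, MP15] and fast-query structures [AAEZ21]. It is

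$$S=O\big(n^{m+\varepsilon}/Q^{\,m-1+(m-1)/(D-1)}\big); \tag{2}$$

see [AAEKS22, AES24]. For uniformly random points in the plane, [AC22] achieves the exponent $3m-4$ and matches the bounds of [AC21]. Cutting curves into pseudo-segments gives better planar bounds for off-line queries and for stabbing [AES24, CCZ24]; see also [CP26] on such cuttings for circles and parabolas. Determining the exponent of $Q$ is the main open problem of [AC22].

### New results

Section 2 defines a geometric invariant $\gamma(\mathcal F)$. Put
$$\kappa=m-1+\gamma(\mathcal F).$$

**Theorem 1.**

(a) For every $\kappa'>\kappa$ and $1\le Q\le n$, $\mathcal F$-range reporting requires $S=\Omega(n^m/Q^{\kappa'})$.

(b) For every $\kappa'<\kappa$ there are $C,\delta>0$ such that, whenever $\log^C n\le Q\le n^\delta$, every set of $n$ points has a data structure with query time $Q$ and space $O(n^m/Q^{\kappa'})$.

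**Theorem 2.**

(a) For $\mathcal P_{2,\Delta}$ we have $\gamma=\binom m2$, so $\kappa=(m-1)(m+2)/2$.

(b) For $\mathcal P_{D,\Delta}$,
$$\frac{m\,\Delta^{D/(D-1)}}{3D}\le\gamma\le\frac{10\,m\,\Delta^{D/(D-1)}}{D}.$$

(c) For polynomial graphs, that is, the span of $X_D$ and all polynomials of degree at most $\Delta$ in $X_1,\dots,X_{D-1}$, we have $\gamma=m\Delta/D$. For circles, that is, the span of $1,x,y,x^2+y^2$, we have $\gamma=3$.

The space lower bounds given by these explicit estimates hold already for slab queries, and in (a) and (b) for the monic slabs of [AC22].

These results strictly improve the exponent of $Q$ in both (1) and (2), for all $D,\Delta\ge2$. (For (2), use Lemma 5.) They remove the $n^{o(1)}$ loss from (1). They also show that the two exponents of [AC21] are optimal for worst-case inputs. The planar exponents are:

| Queries | Previous data structure | Previous lower bound | Optimal |
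|---|---|---|---|
| annuli | 4 | 5 | **5** |
| degree 2 | 8 | 104 | **14** |
| degree 3 | 16 | 656 | **44** |
| degree $\Delta$ | $2m-2$ | $(m-1)(m^2+1)$ | $(m-1)(m+2)/2$ |

Theorem 1(b) uses compactness, so $\delta$ is not explicit, and we do not bound the preprocessing time. For $\mathcal P_{D,\Delta}$ with $D\ge3$, the two halves of Theorem 1 match, but we evaluate $\gamma$ only up to an absolute constant factor.

**Method.** The space of a fast-query structure is governed by the number of vertices in an arrangement of hyperplanes in query space. We show that such an arrangement has a cell in which, measured by crossing distance, it looks translation invariant (Section 6). We then show that this picture is projectively equivalent to the actual geometry (Section 7). Determinant estimates therefore let us colour the hyperplanes so that few vertices are monochromatic. Recursing on the colour classes gives the data structure (Section 5).

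Throughout, $d=D-1$. Implicit constants may depend on $\mathcal F$, $s$ and other fixed parameters.

## 2. The invariant

For a bounded set $A\subset\mathbb R^m$, let
$$\det A=\sup\{|\det(a_1,\dots,a_m)|:a_i\in A\}.$$
Let $U\subset\mathbb R^m\setminus\{0\}$ be compact.

- For $g>0$, a nonzero finite Borel measure $\omega$ on $U$ is **$g$-spread** if there is $c>0$ with $\det A\ge c\,\omega(A)^g$ for all Borel $A\subset U$. Such a measure vanishes on linear hyperplanes. This is a form of Oberlin's affine curvature condition [O03, G19].
- $U$ is a **limit section** of $\mathcal F$ if there are bases $f^k=(f^k_0,\dots,f^k_m)$ of $\mathcal F$ such that every $(t,u)\in\mathbb R\times U$ equals $\lim_k c_kf^k(p_k)$ for some $p_k\in\mathbb R^D$ and nonzero reals $c_k$.

Both notions are preserved by invertible linear maps and by rescalings $u\mapsto\rho(u)u$ with $\rho$ continuous and nonzero. Define
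$$\gamma(\mathcal F)=\inf\{g:\text{some limit section carries a $g$-spread measure}\}.$$

**Example 3.** Let $P_0,q_1=1,q_2,\dots,q_m$ be a basis of $\mathcal F$. Let $Z$ be a compact set on which $P_0=0$ and $\nabla P_0\ne0$. Then $(q_1,\dots,q_m)(Z)$ is a limit section, with $f^k=(kP_0,q_1,\dots,q_m)$. Indeed, for $p\in Z$ and $t\in\mathbb R$ there are $p_k\to p$ with $P_0(p_k)=t/k$ for large $k$.

## 3. Proof of Theorem 1(a)

We choose directions with large determinants at random, in the spirit of [C89], and apply the counting argument of [CR96].

Take a $g$-spread probability measure $\omega$ on a limit section $U$, with $m-1+g<\kappa'$. After restricting, permuting coordinates and rescaling, we may assume $u_1=1$ and $|u_j|\le B$ on $U$. Fix a large integer $r>m$. We may assume that $Q\ge2r$ is an integer. Put $N=\lfloor n/Q\rfloor$.

**Directions.** Draw $u^1,\dots,u^Q$ independently from $\omega$. Almost surely any $m$ of them are linearly independent.

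Suppose some $r$ of them form a set with $\det\le\theta$. Choose $m$ of these with the largest absolute determinant. By Cramer's rule, the other $r-m$ are combinations of those $m$ with coefficients in $[-1,1]$. The set of all such combinations has $\det\le m!\,\theta$, and hence measure $O(\theta^{1/g})$.

The probability that such $r$ vectors exist is therefore $O(Q^r\theta^{(r-m)/g})$. So we can fix the $u^i$ such that any $r$ of them have $\det>\theta$, where
$$\theta=\Omega\big(Q^{-gr/(r-m)}\big).$$

**An abstract instance.** The elements are the pairs $(i,t)$ with $1\le i\le Q$ and $t\in\{0,\dots,N-1\}$. Choose $z$ uniformly from the box
$$N/3\le z_1\le 2N/3,\qquad |z_j|\le N/(3mB)\quad(j\ge2).$$
The answer to $z$ is $\{(i,t):0<u^i\cdot z-t<1\}$. Almost surely it has exactly one element for each $i$.

Any $r$ given elements lie in the answer with probability $O(1/(\theta N^m))$. Indeed, they must have distinct indices $i$, and then $m$ of them confine $z$ to a parallelepiped of volume at most $1/\theta$.

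**Realization.** There are finitely many answers. For each, fix a representative $z$ with no $u^i\cdot z$ an integer. Choose points $p_{i,t}$ such that a multiple of $f^k(p_{i,t})$ approximates $(-t,u^i)$, and put $P_z=f_0^k+\sum_jz_jf_j^k$. For large $k$ the points are distinct, and for every representative $z$ the range

> exactly one of $P_z>0$ and $P_z-f^k_1>0$ holds

contains precisely the points of its answer.

In Example 3 this range selects the same points as the slab $0\le P_z\le1$, and $P_z/k\to P_0$. If $P_0$ is monic in the sense of [AC22], meaning that $X_2^\Delta$ has coefficient $-1$, a positive rescaling makes the slab monic.

**Counting.** A query explores a tree with $O(Q)$ nodes. Mark one node for each output point. Split the marked nodes, in depth-first order, into $\lfloor Q/r\rfloor$ groups of $r$.

At least half of the groups are traversed within $L=O(1)$ steps of the depth-first walk. Each such group is reachable from a single node within $L$ pointer steps. The whole memory has only $O(S)$ sets of $r$ points with this property. Taking expectations over $z$ gives $Q=O(S/(\theta N^m))$, so
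$$S=\Omega\big(n^m/Q^{\,m-1+gr/(r-m)}\big).$$
For large $r$ the exponent is below $\kappa'$. ∎

## 4. Evaluating the invariant

**Lemma 4.** Let $\mathcal B\subset\mathbb Z^d$ have $m$ elements, and let $\pi:\mathbb Z\to\{0,1,2,\dots\}$ be injective. The image of Lebesgue measure on $[1,2]^d$ under $t\mapsto(t^\beta)_{\beta\in\mathcal B}$ is $g$-spread for every $g>\max_i\sum_{\beta\in\mathcal B}\pi(\beta_i)$.

*Proof.* For $a_i\in(0,1]$, an *$(a_1,\dots,a_d)$-tree* consists of $m$ values of the first coordinate, pairwise at least $a_1$ apart, with an $(a_2,\dots,a_d)$-tree in the fibre over each. For $d=0$ it is a point. The lemma follows from two claims.

*Claim 1: a set of measure $\sigma>0$ contains a tree with $\prod a_i=\Omega_\varepsilon(\sigma^{1+\varepsilon})$.*

Let $A_a\subset[1,2]^{d-1}$ be the set of points whose fibre in the last coordinate has length at least $a$. Dyadic pigeonholing gives an $a$ with $a|A_a|=\Omega(\sigma/\log(2/\sigma))$. Take a tree in $A_a$ by induction. In the fibre over each of its points, choose $m$ points pairwise at least $a/(2m)$ apart.

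*Claim 2: for any fixed $\mathcal B$ with at most $m$ elements, a tree contains $|\mathcal B|$ points at which the matrix $(t^\beta)$ has absolute determinant $\Omega\big(\prod_i a_i^{\sum_\beta\pi(\beta_i)}\big)$.*

As in [AC22], we use generalized Vandermonde determinants. For fixed distinct integers $e_j$ and for $\xi_i\in[1,2]$,
$$|\det(\xi_i^{e_j})|=\Theta\Big(\prod_{i<j}|\xi_i-\xi_j|\Big),$$
because the quotient is a Laurent monomial times a Schur polynomial.

Induct on $d$, writing $\beta=(\beta_1,\beta')$. Let $r(\beta')$ count the elements of $\mathcal B$ with tail $\beta'$, and put $\mathcal B_j=\{\beta':r(\beta')>j\}$. Let $\xi_0,\xi_1,\dots$ be the first coordinates of the tree. Over $\xi_j$ choose the $|\mathcal B_j|$ points given by induction for $\mathcal B_j$.

For each $\beta'$, number its columns from $0$. Apply unitriangular column operations so that column $j$ vanishes over $\xi_0,\dots,\xi_{j-1}$. The matrix becomes block triangular. Up to sign, its determinant is the product of the inductive determinants for the $\mathcal B_j$ and one generalized Vandermonde determinant of order $r(\beta')$ for each $\beta'$.

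The latter factor is $\Omega\big(a_1^{\binom{r(\beta')}2}\big)$. Since $\pi$ is injective, $\binom{r(\beta')}2$ is at most the sum of $\pi(\beta_1)$ over the elements with tail $\beta'$. Multiplying these bounds proves Claim 2. ∎

Let $E$ be the sum of the degrees of the $m$ lowest-degree monomials in $d$ variables, including the constant monomial. This is the exponent in the determinant method [BP89], and the homogeneous dimension in [G19].

**Lemma 5.** $\gamma(\mathcal F)\ge E/d$.

*Proof.* Let $\omega$ be $g$-spread on a limit section $U$, normalized to lie in the unit sphere.

Composing a homogeneous form of degree $j$ with $f^k$ gives a $D$-variate polynomial of degree $O(j)$. Hence every matrix of values of degree-$j$ forms at vectors $cf^k(p)$ has rank $O(j^D)$, uniformly in $k$. Rank cannot increase in a limit. So the projective Zariski closure of $\mathbb R\times U$ has Hilbert function $O(j^D)$, and thus dimension at most $D$. It is a cone over the projective closure of $U$, which therefore has dimension at most $d$.

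Consequently $U$ is covered by countably many smooth images of $[0,1]^d$, and one of them has positive measure. Divide that cube into $r^d$ equal subcubes. The image $A$ of some subcube has $\omega(A)=\Omega(r^{-d})$.

Taylor-expand the $m$ coordinate functions on this subcube. Terms of the determinant that repeat a monomial vanish, so $\det A=O(r^{-E})$. Letting $r\to\infty$ gives $gd\ge E$. ∎

If $m>D$ then $E>m-1$, so $\kappa$ exceeds the exponent in (2).

**Proof of Theorem 2.** All upper bounds on $\gamma$ come from Example 3 and Lemma 4. By Section 3, they give space lower bounds for slabs.

*(a)* Take $P_0=X_1-X_2^\Delta$, parametrized by $(t^\Delta,t)$. The $m$ monomials other than $X_2^\Delta$ become distinct powers of $t$. Let $\pi$ send their exponents to $0,\dots,m-1$. This gives $\gamma\le\binom m2=E$, and Lemma 5 gives equality.

*(c)* For graphs, take $P_0=X_D$ and let $\pi$ be the identity on $\{0,\dots,\Delta\}$. Each coordinate sum is $m\Delta/D=E/d$. For circles, take $P_0=y$, on which the other basis elements restrict to $1,x,x^2$.

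*(b), upper bound.* Rename the coordinates $x_0,\dots,x_d$, with $x_0=X_2$. Let $\ell=\lceil\Delta^{1/d}\rceil\ge2$, and write $\Delta=\sum_{i=1}^dc_i\ell^{i-1}$ with integers $0\le c_i\le\ell$. Parametrize
$$x_0=t_1,\qquad x_i=t_i^{\ell}/t_{i+1}\quad(1\le i<d),\qquad x_d=\prod_i t_i^{c_i}.$$
Then $t_i=x_0^{\ell^{i-1}}/M_i$, where $M_1=1$ and $M_{i+1}=M_i^\ell x_i$. By induction, $\deg M_i\le\ell^{i-1}-1$. The parametrization covers an open piece of the zero set of
$$P_0=x_d\prod_iM_i^{c_i}-x_0^\Delta .$$

The first term has degree at most $1+\Delta-\sum c_i\le\Delta$, so $P_0$ is monic of degree $\Delta$. It is irreducible, being linear in $x_d$ with coprime coefficients, and $\partial P_0/\partial x_d\ne0$ on the piece. Hence a polynomial of degree at most $\Delta$ vanishing on the piece is a scalar multiple of $P_0$. So the $m$ monomials other than $x_0^\Delta$ become distinct Laurent monomials $t^\beta$.

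The absolute exponents of $t_i$ in $x_0,\dots,x_d$ sum to at most $2\ell+1$. Over all monomials of degree at most $\Delta$, each $x_j$ has total exponent $(m+1)\Delta/(D+1)\le m\Delta/D$. Choosing $\pi$ with $\pi(e)\le2|e|$ gives
$$\gamma\le(4\ell+2)m\Delta/D\le10\,m\Delta^{1+1/d}/D .$$

*(b), lower bound.* Let $j$ be largest with $\binom{j+d}{d}\le m$, so $j\ge\Delta\ge2$. The monomials of degree at most $j$ have average degree $jd/D$, so $E/d\ge mj/D$. Also
$$\Big(\frac{j+1}{\Delta}\Big)^d\ge\frac{\binom{j+1+d}{d}}{\binom{\Delta+d}{d}}\ge\frac{m+1}{\binom{\Delta+d}{d}}\ge\frac\Delta D .$$
Since $D^{1/d}\le2$, we get $j\ge\frac23(j+1)\ge\Delta^{1+1/d}/3$. Lemma 5 finishes the proof. ∎

## 5. The data structure

Fix $g\in(0,\gamma)$ and put $\kappa'=m-1+g$.

Choose a basis of $\mathcal F$, and let $\Sigma$ be the boundary of its cross-polytope. Every nonzero polynomial is a positive multiple of a point of $\Sigma$. Identify the affine hull of each facet with $\mathbb R^m$. There, an input point $p$ defines the affine function $h_p(P)=P(p)$, which we identify with its oriented zero hyperplane.

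For a generic point set, any $m$ of these hyperplanes meet in exactly one point, called a *vertex*, and no $m+1$ meet. Call such a set $H$ of hyperplanes a *generic $\mathcal F$-arrangement*. Let $V(H,\tau)$ be the number of its vertices in the interior of $\tau$.

We use two standard tools.

**Cuttings** [C93, BS95]. Let $|H|=n$ and fix $\varepsilon>0$. A simplex $\tau$ can be subdivided into $O(r^{m-1+\varepsilon}+V(H,\tau)(r/n)^m)$ simplices, each crossed by at most $n/r$ hyperplanes. Write $n_\sigma$ for the number crossing $\sigma$. Taking $r$ to be a large constant gives, for every $\xi>0$, a subdivision into $O_\xi(1)$ simplices with
$$\sum_\sigma n_\sigma^m\le C_0V(H,\tau)+\xi n^m,\qquad C_0=C_0(m). \tag{3}$$

**Fast queries** [M93]. After linearization, an $\mathcal F$-range query becomes $O(1)$ disjoint simplex queries in $\mathbb R^m$. So a set of $N\le n$ points has a structure with space $O(1+N^m\log^{O(1)}n)$ and query time $\log^{O(1)}n$.

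A *weighted colouring* of $H$ is a partition into classes $H_i$ with positive weights $w_i$ such that $\sum w_i\le\frac12$. Its *cost* on a polytope $\Pi$ is $\sum_iV(H_i,\Pi)\,w_i^{-\kappa'}$.

**Proposition 6 (one good cell).** For all $\alpha,\eta>0$ there is $k$ with the following property. Let $H$ be a generic $\mathcal F$-arrangement of $n\ge m$ hyperplanes, and let $\tau$ be a simplex with $V(H,\tau)\ge\alpha n^m$. Then there exist

- a convex polytope $\Pi\subset\tau$ with at most $2^m$ corners and $V(H,\Pi)\ge n^m/k$, and
- a weighted colouring with all weights at least $1/k$, whose cost on $\Pi$ is at most $\eta V(H,\Pi)$.

We prove this in Sections 6 and 7. First we deduce Theorem 1(b).

**Lemma 7.** There is a constant $C\ge4$ with the following property. Every finite $X\subset\mathbb R^D$ has at most $C$ subsets $X_i$ with weights $w_i\in[1/C,1/2]$, and a cover of $\Sigma$ by at most $C$ $m$-simplices $\sigma$ with index sets $I(\sigma)$, such that:

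1. the sets $X_i$, $i\in I(\sigma)$, are disjoint and cover all $p\in X$ for which $h_p$ takes both signs on $\sigma$;
2. $\sum_{i\in I(\sigma)}w_i\le\frac12$ for each $\sigma$;
3. $\sum_i|X_i|^mw_i^{-\kappa'}\le\frac12|X|^m$.

*Proof.* First let $X$ be generic, with $|X|=n$. Fix a small $\eta$ and work in one facet of $\Sigma$. We maintain a subdivision into finished and unfinished simplices, starting with the facet unfinished. Let $W$ count the vertices interior to unfinished simplices. While $W>\eta n^m$, perform the following round.

Subdivide the unfinished simplices by (3), with $\xi$ so small that $\sum n_\sigma^m\le2C_0W$. The new simplices with $V(H,\sigma)\le n_\sigma^m/(4C_0)$ contain at most $W/2$ vertices in total. In each other simplex, apply Proposition 6 to the hyperplanes crossing it, with $\alpha=1/(4C_0)$. Triangulate $\Pi$ and its complement in $\sigma$ into $O(1)$ simplices. Declare the pieces of $\Pi$ finished, with the colouring obtained.

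The polytope $\Pi$ contains at least a $1/k$ fraction of the vertices in $\sigma$. So a round multiplies $W$ by at most $1-1/(2k)$. The number of rounds, the values of $\xi$ and the number of simplices therefore have bounds independent of $X$.

Give each remaining unfinished simplex one colour, of weight $\frac12$. The total cost is now at most $(1+2^{\kappa'})\eta n^m$.

Next apply (3), with very small $\xi$, separately to each simplex and each of its colour classes. For every resulting cell, the members of that class crossing the cell form one set $X_i$, which gets the weight of the class. Within each simplex, overlay the subdivisions for its colours and triangulate. A final simplex $\sigma$ lies in one cell for each colour, and these cells define $I(\sigma)$.

Properties 1 and 2 hold by construction. Summed over all facets, the left side of property 3 is $O(\eta n^m)$, with a constant independent of $\eta$. Choose $\eta$ accordingly.

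For arbitrary $X$, approximate by generic sets. Along a subsequence, the combinatorial data are constant and the weights and simplices converge. The full-dimensional limit simplices cover $\Sigma$, since their union is closed and dense. Property 1 persists because taking both signs is an open condition. ∎

**Proof of Theorem 1(b).** Let $1,q_1,\dots,q_m$ be a basis of $\mathcal F$. Replace each query polynomial $P$ symbolically by
$$P-\epsilon+\epsilon^2q_1+\dots+\epsilon^{m+1}q_m,$$
with $\epsilon>0$ infinitesimal. This preserves the set of input points where $P>0$. The new polynomial lies on no fixed linear hyperplane of $\mathcal F$. So its ray meets the interior of some simplex in any cover from Lemma 7, and we can find such a simplex in constant time.

Build a tree whose nodes are triples $(X,B,j)$. Here $X$ is a point set, $B$ is a budget, and $j$ is the number of query conditions already resolved. The root holds the input, a budget $B_0\ge2$, and $j=0$.

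- If $j=s$, store $X$ as a list.
- Otherwise, if $B\le1$, store a fast-query structure for $X$.
- Otherwise apply Lemma 7 and create the children $(X_i,w_iB,j)$. For each $\sigma$, also create two children $(X_\sigma^\pm,B/4,j+1)$. These hold the points outside $\bigcup_{i\in I(\sigma)}X_i$, split by the sign of $h_p$ on the interior of $\sigma$.

At an internal node, a query locates its $(j+1)$-st polynomial in a simplex $\sigma$. It visits $X^\pm_\sigma$ and the $X_i$ with $i\in I(\sigma)$, which together partition $X$. At a list, all $s$ conditions are known, so it reports the whole list or nothing. At a fast-query leaf it asks the whole query.

*Time.* Each child has budget in $[B/C,B/2]$, and the visited children have total budget at most $B$. So the tree has depth $O(\log B_0)$ and $B_0^{O(1)}$ nodes, and a query visits $O(B_0)$ nodes at each depth. The query time is $B_0\log^{O(1)}n$.

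*Space.* Give a node the potential $|X|^mB^{-\kappa'}K^{-j}$, where $K=4^{\kappa'+1}C$. Each of the two kinds of children has total potential at most half that of the parent. Hence $\sum|X|^m$ over the fast-query leaves is at most $K^sn^mB_0^{-\kappa'}$. The total space is
$$O\big(n^mB_0^{-\kappa'}\log^{O(1)}n+nB_0^{O(1)}\big).$$

Take $B_0=Q/\log^{O(1)}n$. The second term is negligible when $Q\le n^\delta$. If $Q$ exceeds a sufficiently large power of $\log n$, the logarithms are absorbed by an arbitrarily small decrease of $\kappa'$. Since $g<\gamma$ was arbitrary, the theorem follows. ∎

## 6. Proof of Proposition 6

Suppose the proposition fails for some $\alpha,\eta$. For each $k$ take a counterexample $(H_k,\tau_k)$ with $n_k$ hyperplanes.

Then $n_k\to\infty$. Indeed, if $k\ge\max(4,n_k^m)$, a tiny simplex around one vertex satisfies the conclusion with two colours. We pass to subsequences freely, and sometimes omit the index $k$.

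The *crossing distance* $\operatorname{cr}(z,z')$ is the number of $h\in H$ that are positive at exactly one of $z,z'$.

### 6.1 A grid of vertices

The semialgebraic density theorem [FGLNP12] says the following. If a semialgebraic relation of bounded complexity contains a fixed positive fraction of a product of $m$ finite sets, then it contains a product of subsets, each of a fixed positive relative size.

It gives $G_1,\dots,G_m\subset H$, of a common size $N=\Omega(n)$, such that every choice of $h_i\in G_i$ has $\det(\nabla h_1,\dots,\nabla h_m)>0$ and has its vertex in the interior of $\tau$. In particular the $G_i$ are disjoint. They satisfy:

$(*)$ If $z\ne z'$, then for some $i$ the differences $h(z')-h(z)$, $h\in G_i$, are all positive or all negative.

Otherwise, for each $i$, a convex combination of gradients from $G_i$ would be orthogonal to $z'-z$. These $m$ combinations would have determinant zero, whereas multilinearity makes it positive.

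The following construction is related to the generalized ham-sandwich cuts of [BHJ08]. Let $\psi_{i,j}(z)$ be the $(j+1)$-st largest of the values $h(z)$, $h\in G_i$. For $a\in\{0,\dots,N-1\}^m$, the map $(\psi_{1,a_1},\dots,\psi_{m,a_m})$ is continuous, piecewise affine, and injective by $(*)$. Its image is open by invariance of domain, and closed as a finite union of polyhedra. So it is a homeomorphism of $\mathbb R^m$.

Let $v(a)$ be its zero. This is a vertex inside $\tau$ at which exactly $a_i$ members of $G_i$ are positive. Therefore
$$\operatorname{cr}(v(a),v(a'))\ge|a-a'|_1. \tag{4}$$

Give each grid edge $aa'$ the length $\operatorname{cr}(v(a),v(a'))$. We claim that the total length is at most $mnN^{m-1}=O(N^m)$.

By symmetry, consider the edges in direction 1. For fixed $a_2,\dots,a_m$, the set $\psi_{2,a_2}=\dots=\psi_{m,a_m}=0$ is a curve homeomorphic to a line. By $(*)$, all members of $G_1$ increase together along it. So it passes through the vertices $v(a)$ in order of $a_1$.

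Fix $h\in H$ and a small generic $\xi>0$. If $h$ contributes to the length of an edge, then the hyperplane $h=\xi$ meets the corresponding arc. The curves lie in the union of the $N^{m-1}$ lines $h_2=\dots=h_m=0$ with $h_i\in G_i$. The hyperplane $h=\xi$ meets each line at most once, at a point that is not a vertex and therefore lies on only one curve. So $h$ contributes at most $N^{m-1}$, which proves the claim.

### 6.2 A tangent norm

**Lemma 8.** Along a subsequence, there are a norm $\|\cdot\|$ on $\mathbb R^m$, scales $\rho_k\to\infty$ with $k(\rho_k/n_k)^m\to\infty$, and points $z_y^k\in\tau_k$ for $y\in\mathbb Q^m$, lying on no hyperplane of $H_k$, such that
$$\operatorname{cr}(z^k_y,z^k_{y'})/\rho_k\to\|y-y'\|\qquad\text{for all }y,y'\in\mathbb Q^m.$$

*Proof.* For a subcube $B$ of the grid, let $e(B)$ be the total length of its edges. Call a grid point *tame* if $e(B)\le\Lambda|B|$ for every subcube $B$ containing it. By the Vitali covering lemma, at least half of the points are tame when $\Lambda$ is a large constant.

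If $B$ has side $r$, the average crossing distance between two of its points is at most $r\,e(B)/|B|$. This follows by changing one coordinate at a time.

For tame $a\in B$, apply this bound along a chain of subcubes shrinking to $a$, with sides halving. It shows that the average distance from $a$ to $B$ is $O(r)$. Together with (4), this gives a constant $L$ such that all tame $a,a'$ satisfy
$$|a-a'|_1\le \operatorname{cr}(v(a),v(a'))\le L|a-a'|_1 .$$

Scale the grid and the distances by $1/N$. Along a subsequence, the tame sets converge in Hausdorff distance to a compact $A\subset[0,1]^m$ of measure at least $\frac12$. By Arzelà–Ascoli, the distances converge to a metric $d_\infty$ on $A$ satisfying the same two inequalities.

Embed $(A,d_\infty)$ isometrically in $\ell_\infty$, and extend the embedding to a Lipschitz map $F$ on $\mathbb R^m$. Kirchheim's theorem [K94] states that for almost every $x$ there is a seminorm with
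$$\|F(a)-F(a')\|_\infty=\|a-a'\|+o(|a-x|+|a'-x|).$$
Choose such an $x$ that is also a density point of $A$. Let $a_{y,r}$ be a point of $A$ nearest to $x+ry$. Then $d_\infty(a_{y,r},a_{y',r})/r\to\|y-y'\|$ as $r\to0$. The seminorm dominates $|\cdot|_1$, so it is a norm.

Let $r_k\to0$ sufficiently slowly, and put $\rho_k=r_kN_k$. Take $z^k_y$ to be the vertex of a tame grid point whose scaled position is nearest to $a_{y,r_k}$. Moving these vertices slightly off the hyperplanes changes distances by at most $2m$. ∎

### 6.3 A translation-invariant limit arrangement

Here we use the principle, from [CK10, LR10], that the cuts of a differentiated $L^1$ metric are monotone.

Each $h\in H_k$ has a *pattern* $\chi_h\in\{+,-\}^{\mathbb Q^m}$, given by the signs of $h(z^k_y)$. Put
$$\mu_k=\rho_k^{-1}\sum_{h\in H_k}\delta_{\chi_h}.$$
The nonconstant patterns are covered by the countably many compact open sets $\{\chi(y)\ne\chi(y')\}$. Along a subsequence, $\mu_k$ converges weakly on each of these sets. The limit $\mu$ is a measure on nonconstant patterns with
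$$\mu\{\chi(y)\ne\chi(y')\}=\|y-y'\|. \tag{5}$$

If a rational point $y''$ lies on the segment $yy'$, then (5) shows that the open set $\{\chi(y)=\chi(y')\ne\chi(y'')\}$ is null. So for $\chi\in\operatorname{supp}\mu$, both sign classes are closed under rational convex combinations. Their real convex hulls are disjoint, since intersecting rational polytopes share a rational point.

Hence there is a unique function $\lambda_\chi(y)=t+u\cdot y$ with $|u|=1$ whose sign agrees with $\chi$ wherever it is nonzero. It depends continuously on $\chi$. Let $\bar\mu$ be the image of $\mu$ on $\mathbb R\times S^{m-1}$, symmetrized under $(t,u)\mapsto(-t,-u)$.

**Lemma 9.** $\bar\mu=dt\otimes\omega$ for a finite even measure $\omega$ whose support spans $\mathbb R^m$.

*Proof.* A hyperplane through an interior point of a rational simplex strictly separates two of its corners. So by (5), $\bar\mu$ is locally finite, and the hyperplanes through any given point form a null set. By continuity, the hyperplanes separating any two real points $y,y'$ have measure $\|y-y'\|$.

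For $\varphi\in C_c(\mathbb R^m)$, let $\hat\varphi(t,u)$ be its integral over the hyperplane $t+u\cdot y=0$. Take $y'=y+\epsilon v$, integrate against $\varphi(y)\,dy$, divide by $\epsilon$, and let $\epsilon\downarrow0$. This gives
$$\int|u\cdot v|\,\hat\varphi\,d\bar\mu=\|v\|\int\varphi .$$

An even signed measure on the sphere is determined by its integrals of the functions $|u\cdot v|$ [S14, §3.5]. So the $u$-marginal of $\hat\varphi\bar\mu$ is $(\int\varphi)\,\omega$ for one fixed measure $\omega$. Thus $\bar\mu$ and $dt\otimes\omega$ agree on all functions $\psi(u)\hat\varphi(t,u)$ with $\psi$ continuous.

For fixed $u$, every continuous function of $t$ supported in $[-T,T]$ equals $\hat\varphi(\cdot,u)$ for some $\varphi$ supported in the ball of radius $T+1$. By a partition of unity in $u$, sums of such products approximate every function in $C_c$ uniformly, with bounded supports. So the two measures are equal.

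Finally, the support of $\omega$ spans because $\|v\|=\int|u\cdot v|\,d\omega$ is a norm. ∎

Say that a sequence $\ell=(\ell_k)$ with $\ell_k\in\pm H_k$ has **model** $\lambda$, a nonconstant affine function, if for every rational $y$ with $\lambda(y)\ne0$,
$$\operatorname{sign}\ell_k(z^k_y)=\operatorname{sign}\lambda(y)\quad\text{for all large }k.$$

Every $\lambda(y)=t+u\cdot y$ with $u\in\operatorname{supp}\omega$ is a model. Indeed, by Lemma 9, any finitely many of these sign conditions hold, up to a global sign, on a set of patterns of positive measure. So they hold for a member of $\pm H_k$ for all large $k$, and we can diagonalize.

The next statement is proved in Section 7.

**Proposition 10 (rigidity).** Let $\omega'\le\omega$ be a nonzero even measure that vanishes on linear hyperplanes. Then $\operatorname{supp}\omega'$ is a limit section of $\mathcal F$.

### 6.4 The cell

Choose a basis $u_1,\dots,u_m\in\operatorname{supp}\omega$. Let $Y$ consist of one rational point for each of the $2^m$ strict sign vectors of $(u_j\cdot y)_j$. Choose $T>\max_{j,\,y\in Y}|u_j\cdot y|$, and put
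$$\Pi_k=\operatorname{conv}\{z^k_y:y\in Y\}\subset\tau_k,\qquad K=\{y:|u_j\cdot y|\le T\text{ for all }j\}.$$

For each $j$, there are $\Omega(\rho_k)$ hyperplanes whose pattern on $Y$ is $\pm\operatorname{sign}(u_j\cdot y)$. Choose one for each $j$. The $2^m$ points $z_y^k$ then occupy all the open orthants of these hyperplanes, so their vertex is interior to $\Pi_k$. Hence, for some $c_1>0$ and all large $k$,
$$V(H_k,\Pi_k)\ge c_1\rho_k^m\ge n_k^m/k. \tag{6}$$

**Lemma 11.** Let $x_k\in\Pi_k$. Suppose finitely many sequences $\ell^i$ have models $\lambda^i$ and satisfy $\ell^i_k(x_k)\ge0$ for all large $k$. Then the halfspaces $\lambda^i\ge0$ have a common point.

*Proof.* Otherwise take a minimal infeasible subsystem $\lambda^0,\dots,\lambda^r$. By Farkas' lemma and minimality, its gradients have rank $r$, and $\sum c_i\lambda^i\equiv-1$ with all $c_i>0$. Choose $m-r$ of the $u_j$ that, together with these gradients, span $\mathbb R^m$.

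For each chosen $j$, take sequences $b_j^\pm$ with models $u_j\cdot y\pm T$. For large $k$ we have $b_j^+>0>b_j^-$ on $\Pi_k$. So a convex combination $b_j$ of the two vanishes at $x_k$. If $|u_j\cdot y|>T$, then $b_j(z_y^k)$ has the sign of $u_j\cdot y$ for large $k$.

The vector $(\lambda^i(y))_i$ ranges over the whole hyperplane $\sum c_i\xi_i=-1$, and the chosen values $u_j\cdot y$ can be prescribed independently. So for large $k$, the $m+1$ functions $\ell_k^i,b_j$ attain every strict sign vector in which the $\ell^i_k$ are not all positive.

Their gradients are linearly dependent, so some nontrivial combination $\sum a_i\ell^i_k+\sum a'_jb_j$ is a constant $c$. We may assume $c\le0$. We may also assume that not all $a_i$ are positive: if $c<0$ this follows by evaluating at $x_k$, and if $c=0$ we can negate the combination.

Now take a point where each function has the sign of its coefficient, using the negative sign for zero coefficients. The combination is positive there, a contradiction. ∎

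### 6.5 The colouring

Let $\mathcal C$ be the compact open set of patterns that are nonconstant on $Y$. Only hyperplanes with patterns in $\mathcal C$ meet $\Pi_k$.

Define a measure $\nu_k$ on $\mathcal C^m$ by placing mass $\rho_k^{-m}$ at the patterns of each ordered $m$-tuple of distinct hyperplanes whose vertex is interior to $\Pi_k$. Along a subsequence, $\nu_k\to\nu\le\mu^{\otimes m}$.

A tuple in $\operatorname{supp}\nu$ is a limit of tuples with vertices $x_k\in\Pi_k$. Apply Lemma 11 to both signs of these $m$ sequences, together with sequences having the models $T\pm u_j\cdot y$. It shows that the $m$ model hyperplanes have a common point in $K$.

For fixed normals $u^1,\dots,u^m$, the offsets for which this happens have measure $|K|\,|\det(u^1,\dots,u^m)|$. For a symmetric Borel set $A\subset S^{m-1}$, let $\mathcal C_A$ be the set of patterns in $\mathcal C\cap\operatorname{supp}\mu$ with normal in $A$. Lemma 9 now gives
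$$\nu(\mathcal C_A^m)\le|K|\,\det(A)\,\omega(A)^m. \tag{7}$$

No restriction of $\omega$ to a symmetric set is $g$-spread, since Proposition 10 would then give $\gamma\le g$. So for any $\zeta\in(0,1)$, every symmetric set of positive measure contains a symmetric set $A$ with $\det A<\zeta\,\omega(A)^g$.

A maximal disjoint family of such sets is countable and covers all but a null set. Keep finitely many of them, $A_1,\dots,A_r$, so that the remainder $A_0$ has measure at most $\zeta$. Put
$$w_0=\tfrac14,\qquad w_i=\frac{\omega(A_i)}{4\,\omega(S^{m-1})}\quad(i\ge1).$$
Since $g+m-\kappa'=1$, inequality (7) gives
$$\sum_{i=0}^r\nu(\mathcal C_{A_i}^m)\,w_i^{-\kappa'}=O(\zeta),$$
with a constant independent of $\zeta$.

Approximate the sets $\mathcal C_{A_i}$ in $\mu$-measure by a partition of $\mathcal C$ into clopen sets, closely enough to preserve this estimate. Colour each $h\in H_k$ by the part containing its pattern, and give all other hyperplanes colour $0$. By weak convergence, the cost on $\Pi_k$ is $O(\zeta\rho_k^m)$ for large $k$.

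For small $\zeta$, this is at most $\eta V(H_k,\Pi_k)$ by (6). The weights do not depend on $k$, so eventually they are at least $1/k$. Thus $(H_k,\tau_k)$ is not a counterexample. This proves Proposition 6, given Proposition 10. ∎

## 7. Proof of Proposition 10

Normalize $\omega'$ to a probability measure, and put $U=\operatorname{supp}\omega'$.

### 7.1 Rigid directions

Call $e\ne0$ *rigid* if
$$\{v:\ u\cdot v\ge0\text{ for all }u\in U\text{ with }u\cdot e>0\}=\mathbb R_{\ge0}\,e .$$
Since $U=-U$, the vector $-e$ is then rigid too. We show that a rigid basis exists.

Draw $u_1,\dots,u_m$ independently from $\omega'$. Almost surely they form a basis. Let $e_1,\dots,e_m$ be the dual basis.

Fix $i\ne j$ and condition on the other $m-2$ vectors. For $u$ outside their span, let $\vartheta(u)$ be the angle of its projection to their orthogonal plane. For each set $O$ in a countable base of the topology, $\vartheta(U\cap O)$ has only countably many points that are isolated from one side. Each fibre of $\vartheta$ lies in a hyperplane and so is null. Hence, almost surely, $u_i$ is a limit of points of $U$ from both open sides of $e_j^\perp$.

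By symmetry, both $u_i$ and $-u_i$ are then limits of points $u\in U$ with $u\cdot e_j>0$. So any $v$ in the displayed cone for $e_j$ has $u_i\cdot v=0$ for all $i\ne j$, and $u_j\cdot v\ge0$. Thus every $e_j$ is rigid. Fix such a basis.

### 7.2 A correspondence between points

View $\lambda(y)=t+u\cdot y$ as the linear form $(t,u)$ on $\mathbb R^{m+1}$, evaluated at $(1,y)$. Likewise, each member of $\pm H_k$ is the restriction of a linear form on $\mathcal F$, namely plus or minus evaluation at an input point.

Draw $\lambda_1,\lambda_2,\dots$ independently, with $t$ Gaussian and $u$ distributed as $\omega'$. Almost surely:

- they are dense in $\mathbb R\times U$;
- any $m+1$ of them are linearly independent;
- none of them vanishes at any $(0,e_i)$.

Choose a sequence $\ell_j$ with model $\lambda_j$ for each $j$. Let $\mathcal L$ be the set of pairs $\pm(\ell_j,\lambda_j)$.

Fix a nonprincipal ultrafilter on the indices $k$. Let $R$ and $\mathcal F_R$ be the corresponding ultrapowers of $\mathbb R$ and $\mathcal F$. Then $R$ is an ordered field, $\mathcal F_R$ has dimension $m+1$ over $R$, and each $\ell_j$ is a linear form on $\mathcal F_R$. Write $\operatorname{st}$ for the standard part.

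For nonzero $z\in\mathcal F_R$ and nonzero $x\in\mathbb R^{m+1}$, write $z\sim x$ if
$$\lambda(x)>0\ \Longrightarrow\ \ell(z)>0\qquad\text{for all }(\ell,\lambda)\in\mathcal L.$$
Equivalently, $\ell(z)\ge0$ implies $\lambda(x)\ge0$ for all pairs.

**(A) Every $x$ has some $z\sim x$.** The strict signs of $\lambda_1,\dots,\lambda_j$ at $x$ are attained at $\pm(1,y_j)$ for some rational $y_j$. Take $z_k=\pm z^k_{y_{j(k)}}$, with $j(k)\to\infty$ slowly.

**(B) Every $z$ has some $x$ with $z\sim x$.** Fix $j\ge m+1$. For large $k$, the points $\pm z_y^k$ show that the forms $\ell_{1,k},\dots,\ell_{j,k}$ attain every strict sign vector of $\lambda_1,\dots,\lambda_j$. In particular, these forms span the dual of $\mathcal F$.

Forms in general position have the largest possible number of strict sign vectors, so the two families have the same ones. The strict sign vectors of a central arrangement determine all its sign vectors; that is, topes determine covectors [BLSWZ99, §4.2]. So some unit vector $x_j$ has the same first $j$ signs as $z$. Take a limit point of the $x_j$.

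**(C) If $z\sim(1,y)$ and $z\sim x$, then $x$ is a positive multiple of $(1,y)$.** Otherwise, since $U=-U$ spans, some form in $\mathbb R\times U$ is positive at $(1,y)$ and negative at $x$. By density, so is some $\lambda_j$, which is impossible.

We can therefore define
$$\mathcal D=\{z:z\sim(1,y)\text{ for some }y\},\qquad \phi(z)=y .$$
By (A), choose $q_i\sim(0,e_i)$ for $i=1,\dots,m$.

**(D) Let $z\in\mathcal D$ and $0\ne s\in R$. Then $z+sq_i\ne0$, and every $x$ with $z+sq_i\sim x$ has the form**
$$x=a\,(1,\phi(z))+a'\operatorname{sign}(s)\,(0,e_i),\qquad a,a'\ge0 .$$

By symmetry, take $s>0$. Every pair whose model is positive at both $(1,\phi(z))$ and $(0,e_i)$ has $\ell(z+sq_i)>0$. Such pairs exist, so $z+sq_i\neq0$. Write $x=a(1,\phi(z))+(0,v)$. By density, $at+u\cdot v\ge0$ for all $t>0$ and all $u\in U$ with $u\cdot e_i>0$. Letting $t\to\infty$ gives $a\ge0$. Letting $t\to0$ and using rigidity gives $v\in\mathbb R_{\ge0}e_i$.

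So, within $\mathcal D$, moving along $q_i$ moves the image under $\phi$ monotonically along $e_i$. Statements (B) and (D) also give two rules.

- **Rectangle rule.** If $i\ne j$ and both $z+sq_i$ and $z+s'q_j$ lie in $\mathcal D$, then $z\in\mathcal D$. The reason is that a nonzero $x$ cannot be a multiple of both $(0,e_i)$ and $(0,e_j)$.
- **Hitting rule.** If $z\in\mathcal D$, $(\ell,\lambda)\in\mathcal L$ and $\ell(z+sq_i)=0$, then $z+sq_i\in\mathcal D$ and $\lambda$ vanishes at its image. The reason is that $\lambda(x)=0$, whereas $\lambda(0,e_i)\ne0$.

### 7.3 The correspondence is projective

Fix $(\ell^*,\lambda^*)\in\mathcal L$. By changing the signs of pairs $(q_i,e_i)$ and rescaling by positive factors, arrange that $\ell^*(q_i)=\lambda^*(0,e_i)=1$. The hitting rule gives $q_0\in\mathcal D$ with $\ell^*(q_0)=0$.

Use $\phi(q_0)$ as the origin and the $e_i$ as the coordinate vectors, so that $\lambda^*(y)=\sum y_i$. Define
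$$J_i=\{s\in R:q_0+sq_i\in\mathcal D\},\qquad \phi(q_0+sq_i)=F_i(s)\,e_i .$$
By (D), each $F_i:J_i\to\mathbb R$ is nondecreasing.

Let $i,j,l$ be distinct; this is where $m\ge3$ is used. Take $s\in J_i$ and $s'\in J_j$, and put $s''=-s-s'$.

1. By the rectangle rule, $q_0+sq_i+s'q_j$ lies in $\mathcal D$. By (D), its image is $F_i(s)e_i+F_j(s')e_j$.
2. By the hitting rule for $\ell^*$, adding $s''q_l$ gives a point of $\mathcal D$ whose image has $l$-th coordinate $-F_i(s)-F_j(s')$.
3. Two more uses of the rectangle rule remove $s'q_j$ and then $sq_i$. Neither step changes the $l$-th coordinate.

Hence
$$-s-s'\in J_l,\qquad F_l(-s-s')=-F_i(s)-F_j(s'). \tag{8}$$

Setting $s'=0$ gives $J_l=-J_i$ and $F_l(-s)=-F_i(s)$ for all $i\ne l$. Since there are at least three indices, all the $J_i$ equal one symmetric set $J$, and all the $F_i$ equal one odd function $F$. By (8), $J$ is a group and $F$ is additive.

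Now take any $(\ell,\lambda)\in\mathcal L$, and write $\lambda=t+\sum u_iy_i$ in the new coordinates. Assume $t\ne0$; by general position this excludes only finitely many pairs. The hitting rule gives
$$F\big(-\ell(q_0)/\ell(q_i)\big)=-t/u_i. \tag{9}$$

In particular, there is $s_0>0$ with $F(s_0)>0$. Put $c=s_0/F(s_0)$. For $s\in J$ and integers $a,b$ with $b>0$, the inequality $bs\le as_0$ implies $bF(s)\le aF(s_0)$, and likewise with both inequalities reversed. So $F(s)=\operatorname{st}(s/c)$.

Let $f=(q_0,cq_1,\dots,cq_m)$. Then (9) becomes
$$\operatorname{st}\Big(\frac{t}{\ell(q_0)}\,\big(\ell(f_0),\dots,\ell(f_m)\big)\Big)=(t,u_1,\dots,u_m). \tag{10}$$
The right-hand sides span $\mathbb R^{m+1}$, so $f$ is a basis of $\mathcal F_R$.

Represent $f$ by tuples $f^k$ of real polynomials. For each $j$, there is an index $k$ at which $f^k$ is a basis and the first $j$ instances of (10) hold with error below $1/j$. Each $\ell_k$ is plus or minus evaluation at a point $p$. So, along these indices, each right-hand side of (10) is a limit of multiples of vectors $f^k(p)$.

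Undoing our change of coordinates applies one fixed invertible linear map to these bases. The vectors obtained as limits are then dense in $\mathbb R\times U$, and a diagonal argument gives all of $\mathbb R\times U$. So $U$ is a limit section. This proves Proposition 10 and completes the proof of Theorem 1. ∎
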